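\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
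\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Nm}{Nm}

\title{Potential modularity and polynomial Shafarevich bounds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{Abstract.}
\begin{abstract}
We bound the Faltings height of an abelian variety of $\GL_2$-type over a totally real field of odd degree by a power of the product of the discriminant and the bad primes. The exponent is effective. It depends only on the degree, the dimension, and one rational prime above which the reduction is potentially good.

Over totally real fields of even degree we prove a bound of the same shape, with an exponent depending also on the field, under a local condition at a single prime. Any prime of bad semistable reduction satisfies the condition.
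\end{abstract}

\section{Introduction.}

Faltings \cite{faltings} proved that only finitely many abelian varieties of given dimension over a number field have good reduction outside a given finite set. His proof does not bound their heights. For abelian varieties of $\GL_2$-type over $\Q$, von K\"anel \cite{vk} used Serre's modularity conjecture to obtain a bound polynomial in the product of the bad primes. Alp\"oge \cite[Theorem 1.1]{alpoge} showed that potential modularity already gives a computable bound, over every totally real field of odd degree. That bound comes with no rate of growth, because it is the outcome of unbounded searches for totally real points, one for each possible residual representation.

We strengthen Alp\"oge's theorem in two ways. We make the bound polynomial, both in the bad primes and in the discriminant of the field. We also treat fields of even degree, leaving out only the abelian varieties which acquire good reduction over an abelian extension of every completion.

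The main step is a quantitative potential modularity theorem. A parity argument gives a prime $p$, independent of the conductor, at which the residual representation is irreducible. All the twisted moduli problems that arise can then be solved on twists of a single curve over $\Q$. A single linear system on that curve contains a suitable totally real divisor for every twist, and the geometry of numbers finds a small one. Finally we bound the heights of Jacobians of Shimura curves by a formula of Yuan and Zhang.

\subsection{Main theorems.}

An abelian variety $A/K$ is \emph{of $\GL_2$-type} if $\End_K(A)\otimes\Q$ contains a number field of degree $\dim A$. We write $h(A)$ for the stable Faltings height and $D_K$ for the absolute discriminant of $K$. For a finite set $S$ of primes of $K$ put $N_S:=\prod_{v\in S}\Nm v$.

For a rational prime $\ell$, let $\cA(g,K,S,\ell)$ be the set of isomorphism classes of $g$-dimensional $A/K$ of $\GL_2$-type which have good reduction outside $S$ and potentially good reduction above $\ell$. The last condition is empty if no prime of $S$ divides $\ell$.

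\begin{defn}
A prime $v$ of $K$ is \emph{discrete} for $A/K$ if there is no finite abelian extension of $K_v$ over which $A$ has good reduction.
\end{defn}

A prime at which the reduction is not potentially good is discrete. So is a prime $v$ at which inertia acts tamely through a finite group of order not dividing $\Nm v-1$.

\begin{thm}\label{main}
Let $K$ be totally real of degree $d$, and let $A\in\cA(g,K,S,\ell)$. If $d$ is even, assume that $A$ has a discrete prime. Then
\begin{equation}\label{mainbound}
h(A)\leq (2D_KN_S)^{\kappa}.
\end{equation}
The exponent $\kappa$ is effectively computable from $(d,g,\ell)$ if $d$ is odd, and from $(K,g,\ell)$ if $d$ is even.
\end{thm}

Abelian varieties over $K$ with bounded dimension, bounded height and good reduction outside $S$ can be listed in finite time. So taking $d$ odd and $\ell\nmid N_S$ recovers \cite[Theorem 1.1]{alpoge}.

In the next three statements $K$ is any totally real field, no discrete prime is assumed, and $\kappa$ has the same dependence as in Theorem \ref{main}.

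\begin{thm}\label{potmod}
Every $A\in\cA(g,K,S,\ell)$ becomes modular over a totally real Galois extension $K'/K$ with $[K':K]\leq\kappa$ and $D_{K'}\leq(2D_KN_S)^\kappa$.
\end{thm}

\begin{cor}\label{count}
The set $\cA(g,K,S,\ell)$ meets at most $(2D_KN_S)^\kappa$ isogeny classes. If $d$ is odd, it has at most $(2D_KN_S)^\kappa$ elements.
\end{cor}

\begin{cor}\label{semistable}
Fix $K$, $g$, and a finite set $S_0$ of primes of $K$. Then \eqref{mainbound} holds for all $S$, all $\ell$, and all $A\in\cA(g,K,S,\ell)$ which are semistable outside $S_0$, apart from a finite set of $A$ depending only on $(K,g,S_0)$.
\end{cor}

We do not determine this finite set effectively.

For applications to rational points, say that a projective variety $Y$ is \emph{of Hilbert type} if it carries a polarized abelian scheme with real multiplication whose classifying map to the Hilbert modular stack is finite. We regard the abelian scheme and a projective embedding of $Y$ as part of the data.

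\begin{cor}\label{points}
Let $Y$ be of Hilbert type over a totally real field $K_0$, and let $d$ be odd. There is an effectively computable $\kappa=\kappa(Y,d)$ such that $h(P)\leq(2D_K)^\kappa$ for every totally real $K\supseteq K_0$ of degree $d$ over $\Q$ and every $P\in Y(K)$.
\end{cor}

Our last result gives examples for which the parity of the degree plays no role.

\begin{thm}\label{example}
Let $Y/\Q$ be smooth, geometrically irreducible, of positive dimension, and of Hilbert type. Suppose that the fibre over some point of $Y(\Q)$ does not have potentially good reduction everywhere. Then there is a finite surjection $V\to Y$, with $V/\Q$ geometrically irreducible, such that the totally real points of $V$ are Zariski dense and $V(K)$ is finite and effectively computable for every totally real number field $K$. Such $Y$ exist in every positive dimension.
\end{thm}

\subsection{Remarks.}

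One would like \eqref{mainbound} for all totally real fields, with no local hypothesis and with $\kappa=\kappa(d,g)$. We fall short of this in two respects. First, if $d$ is even and there is no discrete prime, then the Hilbert modular form does not transfer to a Shimura curve, and we obtain no height bound. This is the case for which Blasius \cite{blasius} has only a conditional construction of the associated abelian variety. Second, our exponent depends on $\ell$, and in even degree on $K$. This dependence enters only through Lemma \ref{irreducible}. For abelian varieties with potentially good reduction everywhere one can always take $\ell=2$.

Over $\Q$, polynomial bounds from modularity are due to Murty--Pasten \cite{mp} and von K\"anel \cite{vk}, and von K\"anel--Kret \cite{vkk} applied them to Hilbert moduli schemes. For $g=1$, Baker's method applies over any number field. Alp\"oge \cite{alpoge2} gave an effective bound for the number of abelian varieties of $\GL_2$-type.

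Apart from \cite{alpoge}, the closest work over other totally real fields is that of Sun \cite{sun} and Bhargava--Burungale \cite{bb}. They prove polynomial height bounds, over a fixed field, in a particular one-parameter family of quaternionic abelian surfaces. In \cite{bb} modularity comes from a dihedral representation modulo $3$, and a supercuspidal place is imposed to handle even degree. Both papers compare heights with Jacobians of Shimura curves, so Proposition \ref{shimura} below should be seen as a uniform version of a known step.

Asiryan \cite{asiryan} reports that Alp\"oge and an anonymous collaborator have announced an effective height bound for points on all plane curves of genus at least two. We know this announcement only through that report and do not use it. It should supersede the one-dimensional cases of Corollary \ref{points} and Theorem \ref{example}. Theorem \ref{main} concerns moduli spaces of arbitrary dimension, and we know no way to deduce it from a bound for curves.

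We borrow several ideas. The use of two primes and of Moret-Bailly's theorem \cite{mb} is Taylor's \cite{taylor02}. Descent to the fixed field of a $2$-Sylow subgroup appears in \cite{snowden,alpoge}, and descent to that of a decomposition group in \cite{dieulefait}. Lemma \ref{irreducible} follows the usual analysis of isogeny characters; for its uniformity in the field compare Banwait--Derickx \cite{banwait}. Pasten \cite{pasten} used the Yuan--Zhang formula to bound heights of elliptic curves. Our passage from the height of a point to the height of a Jacobian is modelled on Javanpeykar's \cite{javanpeykar}.

\section{Preliminaries.}

The letter $c$ denotes a positive constant which is effectively computable from the parameters of the statement being proved. It may change from line to line. We write $G_K:=\Gal(\Qbar/K)$, and we fix embeddings of $\Qbar$ in $\CC$ and in each $\Qbar_p$.

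We use the following standard facts about number fields $L$ of degree at most $n$, with $c=c(n)$. If $L$ is unramified outside the primes dividing an integer $R\geq2$, then $D_L\leq R^c$. Every point of $L\otimes\R$ is within distance $cD_L^{1/2}$ of $\oo_L$. There are at most $(2X)^c$ such fields with $D_L\leq X$.

\subsection{Galois representations and modularity lifting.}

Let $F$ be totally real. Say that $\rho:G_F\to\GL_2(\Qbar_p)$ has \emph{weight two} if it is continuous, finitely ramified, totally odd, and de Rham with the Hodge--Tate weights of the Tate module of an elliptic curve at every embedding $F\to\Qbar_p$. Say that it is \emph{modular} if it is attached to a cuspidal Hilbert eigenform of parallel weight two. Write $\rhobar$ for its semisimplified reduction, with coefficients in $\Fbar_p$.

Let $A/F$ be of $\GL_2$-type, with $E\subseteq\End_F(A)\otimes\Q$ a field of degree $g=\dim A$. Then $V_p(A)\otimes\Qbar_p$ is the sum of two-dimensional representations $\rho_{A,\iota}$, indexed by the embeddings $\iota:E\to\Qbar_p$.

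\begin{lem}\label{basic}
Each $\rho_{A,\iota}$ is irreducible and of weight two, and $A$ is $F$-isogenous to a power of an $F$-simple abelian variety.
\end{lem}

\begin{proof}
Fix a real place of $F$. The two eigenspaces $H^\pm$ of complex conjugation on $H_1(A(\CC),\Q)$ are $E$-stable of dimension $g$, so they are lines over $E$. This gives oddness. Since $\Lie(A)\otimes_F\R\cong H^+\otimes\R$, the module $\Lie(A)$ is free of rank one over $E\otimes F$, which gives the Hodge--Tate weights.

The same isomorphism shows that $\End_F(A)\otimes\Q$ acts faithfully on $H^+$. So $E$ is its own centralizer, and irreducibility follows from Faltings' theorems \cite{faltings}. Finally, an isotypic component of $A$ defines a nonzero $E$-subspace of $H^+$, so it is all of $A$.
\end{proof}

The $\rho_{A,\iota}$ form a compatible system, and Galois conjugates of eigenforms are eigenforms. So if one of them is modular then all are, for every $p$. We then call $A$ modular.

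\begin{thm}\label{lifting}
Let $p\geq7$, and let $\rho:G_F\to\GL_2(\Qbar_p)$ have weight two.
\begin{enumerate}
\item If $\rhobar|_{G_{F(\zeta_p)}}$ is irreducible and $\rhobar$ is the reduction of a modular representation, then $\rho$ is modular.
\item If $\rhobar$ is irreducible, $\rhobar|_{G_{F(\zeta_p)}}$ is a sum of two distinct characters, and the quadratic subextension of $F(\zeta_p)/F$ is totally real, then $\rho$ is modular.
\item If $F'/F$ is a totally real solvable Galois extension and $\rho|_{G_{F'}}$ is irreducible, then $\rho$ is modular if and only if $\rho|_{G_{F'}}$ is.
\end{enumerate}
\end{thm}

Part (1) is contained in \cite[Th\'eor\`eme 3.2.2]{bd}, which rests on work of Kisin, Gee, and Barnet-Lamb--Gee--Geraghty; compare \cite[Theorem 2]{fls}. Part (2) is \cite[Theorem 1.2]{thorne}. Part (3) follows from cyclic base change \cite{langlands}.

\subsection{A prime of residual irreducibility.}

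\begin{lem}\label{irreducible}
Let $K$ be totally real of degree $d$. There is a prime $p\geq 7$ with $p\equiv1\pmod{4d}$ such that $\rhobar_{A,\iota}$ is irreducible for all $S$, all $A\in\cA(g,K,S,\ell)$, and all $\iota:E\to\Qbar_p$. It is effectively computable from $(d,g,\ell)$ if $d$ is odd, and from $(K,g,\ell)$ if $d$ is even.
\end{lem}

\begin{proof}
Put $m:=\#\GL_{2g}(\Z/12)$. Choose
$$p\equiv1\pmod{4dm},\qquad p>(2\ell^{md})^{(2g)^d}.$$
If $d$ is even we ask for more. By Dirichlet's unit theorem, for each nonempty proper subset $I\subset\Hom(K,\Qbar)$ there is a unit $u_I$ with $\prod_{\sigma\in I}\sigma(u_I)^m\neq1$. We require that $p$ split completely in $K$ and divide the norm of none of the numbers $\prod_{\sigma\in I}\sigma(u_I)^m-1$.

Suppose that a character $\psi:G_K\to\Fbar_p^\times$ occurs in $\rhobar_{A,\iota}$. Then it is a constituent of $A[p]\otimes\Fbar_p$. View it as an id\`ele class character $\prod_v\psi_v$, with uniformizers corresponding to arithmetic Frobenius elements. Let $L:=K(A[12])$. For each prime $v$ of $K$ choose a prime $w$ of $L$ above it. Let $e_w$ be its absolute ramification index, and put $n_v:=[L_w:K_v]$, a divisor of $m$. By Raynaud's criterion $A/L$ is semistable. Hence $\psi^m$ is unramified outside $p$. It is also trivial at the real places, because $m$ is even.

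Let $v\mid p$. Over $L_w$, the module $A[p]$ is an extension of an unramified module by a finite flat one, and $e_w\leq md<p-1$. By \cite[Corollaire 3.4.4]{raynaud}, the restriction of $\psi$ to inertia at $w$ is a product of fundamental characters with exponents in $[0,e_w]$. These exponents are unique, and $\psi$ is invariant under Frobenius at $w$, so we may take the level of the fundamental characters to be the residue degree of $w$. It follows that
$$\psi_v(u)^{n_v}=\psi_v(\Nm_{L_w/K_v}u)=\overline u^{\,-s_w}\qquad(u\in\Z_p^\times)$$
for an integer $s_w$ with $0\leq s_w\leq[L_w:\Q_p]$. The restriction of $\psi_v$ to $\Z_p^\times$ is a power of $u\mapsto\overline u$, and $n_v\mid p-1$. Therefore $n_v\mid s_w$. With $t_v:=s_w/n_v$ we get
\begin{equation}\label{atp}
\psi_v(u)^m=\overline u^{\,-mt_v}\quad(u\in\Z_p^\times),\qquad t_v\in\Z,\quad 0\leq t_v\leq[K_v:\Q_p].
\end{equation}

Let $v\mid\ell$. Then $A$ has good reduction at $w$, and the value of $\psi$ at Frobenius at $w$ is the reduction of a Frobenius eigenvalue $\alpha_w$. So $\psi_v(\ell)^m$ is the reduction of $\alpha_w^{e_wm/n_v}$. Let $\beta$ be the product of these algebraic integers over all $v\mid\ell$. It has degree at most $(2g)^d$, and all its conjugates have absolute value $\ell^{md/2}$.

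Evaluating $\psi^m$ on the principal id\`ele $\ell$ gives $\beta\equiv\ell^{mt}$ modulo a prime above $p$, where $t:=\sum_{v\mid p}t_v\leq d$. The norm of $\beta-\ell^{mt}$ has absolute value less than $p$. So $\beta=\ell^{mt}$ and $t=d/2$. For odd $d$ this is a contradiction.

For even $d$, the primes above $p$ correspond to the embeddings of $K$, and $t_v\in\{0,1\}$. The set $I$ of embeddings with $t_v=1$ has $d/2$ elements. Evaluating $\psi^m$ on $u_I$ and using \eqref{atp} gives $\prod_{\sigma\in I}\sigma(u_I)^m\equiv1$ modulo a prime above $p$. This contradicts the choice of $p$.
\end{proof}

\subsection{A polynomial form of Moret-Bailly's theorem for twists.}

The first lemma is the local step of \cite{mb}.

\begin{lem}\label{split}
Let $k$ be $\R$ or $\Q_q$. Let $X/k$ be a smooth projective geometrically irreducible curve, $D$ a divisor of positive degree on $X$, and $\Omega\subseteq X(k)$ a nonempty open set. Then there are arbitrarily large $b$ for which $bD$ is linearly equivalent to a sum of distinct points of $\Omega$.
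\end{lem}

\begin{proof}
We may assume that $e:=\deg D$ is at least the genus. Then the map $X^e\to\Jac X$ given by $(z_i)\mapsto\sum z_i-D$ is surjective. As $\Omega^e$ is Zariski dense, the map is a submersion on a nonempty open set $\Omega'\subseteq\Omega^e$. So the image of $\Omega'$ contains a set $x+T$, with $T$ a symmetric neighbourhood of $0$ in the compact group $(\Jac X)(k)$.

There are arbitrarily large $b\geq3$ with $bx\in T$. For such $b$, the identity $0=(b-1)x+(x-bx)$ shows that $bD$ is equivalent to the sum of $b$ blocks of points, each block lying in $\Omega'$. If two of these points coincide, move one slightly and compensate in a block containing neither. A small motion creates no new coincidence, so finitely many steps make the points distinct.
\end{proof}

\begin{prop}\label{twists}
Let a finite group $G$ act over $\Q$ on a smooth affine geometrically irreducible curve $Z/\Q$. Let $\tau\in G$ satisfy $\tau^2=1$, and suppose that $\tau\overline z=z$ for some $z\in Z(\CC)$. For each $n$ there is an effectively computable $c=c(Z,G,\tau,n)$ with the following property.

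Let $K$ be totally real, let $M/K$ be Galois with $[M:\Q]\leq n$, and let $\varphi:\Gal(M/K)\to G$ be a homomorphism taking every complex conjugation to a conjugate of $\tau$. Then there are a totally real Galois extension $K'/K$ and a point $z\in Z(\Qbar)$ such that $\varphi(\sigma)\sigma(z)=z$ for all $\sigma\in G_{K'}$, and
$$K'\cap M=K,\qquad [K':K]\leq c,\qquad D_{K'}\leq(2D_M)^c.$$
\end{prop}

\begin{proof}
\emph{Step 1: choices independent of $K$, $M$ and $\varphi$.} Let $X$ be the smooth compactification of $Z$, and $\gamma$ its genus. Apply Lemma \ref{split} to the real form of $X$ with conjugation $z\mapsto\tau\overline z$. We get a multiple $D$ of the reduced divisor $X-Z$, of degree $r\geq2\gamma+2$, with the following property. Put $W:=H^0(X,\mathcal O(D))$, a representation of $G$ over $\Q$. Then some $f_\infty\in W\otimes\CC$ satisfies $\tau\overline{f_\infty}=f_\infty$ and has $r$ distinct zeros in $Z$, all satisfying $\tau\overline z=z$.

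Fix a $G$-stable lattice $W_\Z\subset W$, and a norm on $W\otimes\CC$ invariant under $G$ and complex conjugation. Fix a nonzero homogeneous $G$-invariant integral polynomial $\Delta$ on $W_\Z$ which vanishes at every function not having $r$ distinct zeros in $Z$. After perturbing $f_\infty$ we may assume $\Delta(f_\infty)\neq0$. Choose $\varepsilon>0$ such that, if $\tau\overline f=f$ and $\|f-f_\infty\|\leq\varepsilon$, then $\Delta(f)\neq0$ and all zeros of $f$ satisfy $\tau\overline z=z$.

Let $T$ be the variety of tuples $(f,z_1,\ldots,z_r)$, where $\Delta(f)\neq0$ and the $z_i$ are the zeros of $f$ in some order. It is a finite \'etale $G$-equivariant cover of $\{\Delta\neq0\}$. It is geometrically irreducible, because the hyperplane sections of a curve in characteristic zero have full symmetric monodromy \cite[Chapter III, \S1]{acgh}. Spread the cover out over some $\Z[1/c_0]$, with geometrically irreducible fibres and with $n!\mid c_0$.

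Embed $T$ equivariantly in a linear representation of $G$. Its twists over finite fields by elements of $G$ are then affine varieties of bounded degree in a fixed dimension. By the effective Lang--Weil estimate \cite{cm}, we may enlarge $c_0$ so that:
\begin{equation}\label{langweil}
\parbox{0.8\textwidth}{for every finite field $k$ of characteristic prime to $c_0$ and every $a\in G$, some point of $T(\overline k)$ is fixed by $a\circ\mathrm{Frob}_k$.}
\end{equation}
All these data can be found effectively, since the conditions at the real place are semialgebraic.

\emph{Step 2: local targets.} Put $\Gamma:=\Gal(M/K)$. Write $\sigma*x:=\varphi(\sigma)\sigma(x)$ for the twisted Galois action on points of $Z$, $W$ and $T$.

For each conjugacy class of $\Gamma$ choose a prime $\qq\nmid c_0$ of $K$, unramified in $M$, with that Frobenius class and with $\Nm\qq\leq(2D_M)^c$. This is possible by \cite[Theorem 1.1]{lmo}, which provides an unramified prime in any given class with norm at most an effective absolute power of twice the discriminant. We apply it to $M(\zeta_{c_0^{n+2}})/K$, in which all primes dividing $c_0$ ramify. Let $\mathfrak t$ be the product of the chosen primes.

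For each chosen $\qq$, fix a prime $\mathfrak Q$ of $M$ above it. By \eqref{langweil} there is a point of $T$ over $\oo_M/\mathfrak Q$ fixed by the twisted action of the decomposition group. Take its first coordinate and transport it by $\Gamma$ to the other primes above $\qq$. This defines a $\Gamma$-invariant element
$$f_{\mathfrak t}\in W_\Z\otimes(\oo_M/\mathfrak t\oo_M).$$

Similarly, above each real place of $K$ fix an embedding $M\to\CC$. Its complex conjugation has image $a\tau a^{-1}$ for some $a\in G$. Take $af_\infty$ at this embedding and transport it by $\Gamma$. This defines a $\Gamma$-invariant element $f_\R\in W\otimes M\otimes\R$, of supremum norm $\|f_\infty\|$.

\emph{Step 3: a small global function.} The lattice $W_\Z\otimes\mathfrak t\oo_M$ has covering radius at most $R:=(2D_M)^c$. So there is an $x\in W_\Z\otimes\oo_M$ which reduces to $f_{\mathfrak t}$ and lies within distance $R$ of $(R/\varepsilon)f_\R$. Put
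$$f:=\sum_{\sigma\in\Gamma}\sigma*x.$$
Then $f$ is invariant under the twisted action, it reduces to $\#\Gamma\cdot f_{\mathfrak t}$, and $\|f\|\leq(2D_M)^c$. Moreover a positive real multiple of $f$ is within distance $\varepsilon$ of $f_\R$. In particular $\Delta(f)\neq0$.

The twisted action of $G_K$ permutes the $r$ zeros of $f$. Let $K'$ be the fixed field of the kernel of this permutation action, and let $z$ be any zero. Then $K'/K$ is Galois of degree at most $r!$. By the choice of $\varepsilon$, complex conjugations fix every zero, so $K'$ is totally real.

At a chosen prime $\mathfrak Q$, both $\#\Gamma$ and $\Delta(f)$ are units. So reduction is a bijection on the fibre of $T$ over $f$, equivariant for the twisted action of the decomposition group. The reduced fibre has a fixed point by construction, so the decomposition group fixes every zero of $f$. Thus all the chosen $\qq$ split completely in $K'$. Their Frobenius classes exhaust $\Gamma$, and hence $K'\cap M=K$.

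Finally $K'M/M$ is unramified outside $c_0\Delta(f)$, whose norm has absolute value at most $(2D_M)^c$. Since $K'M$ has bounded degree, this gives $D_{K'}\leq(2D_M)^c$.
\end{proof}

\subsection{Heights of Jacobians of Shimura curves.}

Let $F$ be totally real of degree $n\geq2$. Let $\Sigma$ be empty if $n$ is odd, and let it consist of one prime of $F$ if $n$ is even. Let $\BB$ be the incoherent quaternion algebra over the ad\`eles of $F$ ramified exactly at $\Sigma$ and at the real places. Fix a maximal order $\oo_\BB$ in its finite part. Let $X_m/F$ be the Shimura curve whose level is the kernel of $\oo_\BB^\times\to(\oo_\BB/m)^\times$.

The curve $X_m$ is smooth, projective and connected, but need not be geometrically connected. At each real place of $F$ it is uniformized by the quaternion algebra which is split at that place and agrees with $\BB$ elsewhere. This is a division algebra.

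We need two results of Yuan and Zhang. The first \cite[\S4.2, Theorem 4.7]{yz} is the existence of a hermitian $\Q$-line bundle $\cL$ on an integral model of $X_1$, with the following description. Suppose $m\geq3$. On $X_m$ the pullback of $\cL$ is the canonical bundle, with metric $\|dz\|=2\,\mathrm{Im}\,z$. At a prime not dividing $m$, the minimal regular model of $X_m$ is semistable, and the pullback of $\cL$ is its relative dualizing sheaf.

The second \cite[Theorem 1.7]{yz} is a height formula. Let $H/F$ be a CM quadratic extension in which the prime of $\Sigma$, if any, is inert. Let $\eta$ be its quadratic character, and embed its ad\`eles in $\BB$ so that $\widehat\oo_H\subseteq\oo_\BB$. If $P$ is a point of the tower fixed by $H^\times$, then its absolute height satisfies
\begin{equation}\label{yzformula}
n\,h_{\cL}(P)=-\frac{L'(0,\eta)}{L(0,\eta)}+\frac12\log\frac{N_\Sigma}{\Nm\,\mathrm{disc}(H/F)}.
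\end{equation}
Here $L(s,\eta)$ is the finite $L$-function.

\begin{prop}\label{shimura}
Let $m$ be a positive integer divisible by $12$ and by the prime of $\Sigma$, if any. Let $J/F$ be the Jacobian of $X_m$. Then $\dim J$ and $h(J)$ are at most $(D_Fm)^c$, with $c=c(n)$ effectively computable.
\end{prop}

\begin{proof}
\emph{Step 1: hyperbolic geometry.} At any embedding of $F$, a component of $X_m(\CC)$ is the quotient of the upper half-plane by the group of units of a maximal order which have totally positive reduced norm and are congruent to $1$ modulo $m$. For a noncentral element $x$ of this group put
$$\delta:=\frac{\mathrm{Trd}(x)^2-4\,\mathrm{Nrd}(x)}{\mathrm{Nrd}(x)}\in m^2\oo_F.$$
It is nonzero because the algebra is a division algebra. It lies in $[-4,0]$ at the $n-1$ ramified real places. At the split place we therefore have $|\delta|\geq m^{2n}/4^{n-1}\geq m^2$, and also $\delta\geq-4$. So $x$ is hyperbolic, and its translation length $\lambda$ satisfies $4\sinh^2(\lambda/2)=\delta\geq m^2$.

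This argument works for any $m\geq3$. So the groups of levels $3$, $4$ and $m$ act freely modulo their centres, the components have genus at least two, and $X_m$ is \'etale over $X_3$ and $X_4$. For our $m\geq12$ we get $\lambda/2>\log3$. Hence, in any uniformization of a component of $X_m$ by the unit disc, the disc $|u|<1/2$ embeds.

The number of geometric components of $X_1$ is the narrow class number of $F$. By Shimizu's volume formula \cite[Chapter 39]{voight}, each has area at most $cD_F^{3/2}N_\Sigma$. The degree of $X_m\to X_1$ is at most $m^{4n}$. So Gauss--Bonnet gives $\dim J\leq(D_Fm)^c$.

\emph{Step 2: a point of small height.} If $\Sigma$ is empty, take $H:=F(i)$. If $\Sigma=\{v\}$, choose $x^2+ax+b\in\oo_F[x]$ irreducible modulo $v$, with all conjugates of $a$ and $b$ bounded by $(D_Fm)^c$. Add to $b$ a multiple of $m$, again bounded by $(D_Fm)^c$, to make the discriminant totally negative. Let $H$ be the splitting field. In both cases $D_H\leq(D_Fm)^c$.

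The class number formula gives $L(0,\eta)\geq1/w_H\geq1/c$, where $w_H$ is the number of roots of unity in $H$. The convexity bound and Cauchy's estimate give $|L'(0,\eta)|\leq D_H^c$. So by \eqref{yzformula} there is a point $P\in X_m(\Qbar)$ with
\begin{equation}\label{smallpoint}
h_\cL(P)\leq(D_Fm)^c.
\end{equation}

\emph{Step 3: the primes dividing the level.} Let $X$ be the geometric component of $X_m$ containing $P$. Choose a number field $L\supseteq F$ over which $P$ is defined, and over which $X$ and its images in $X_3$ and $X_4$ are defined and semistable. Let $\cX/\oo_L$ be the minimal regular model of $X$. Give its relative dualizing sheaf $\omega_\cX$ the metric above, and put $h_\omega(P):=\widehat{\deg}\,P^*\omega_\cX/[L:\Q]$. We claim that
\begin{equation}\label{compare}
h_\omega(P)\leq h_\cL(P)+\sum_{q\mid m}\log(qm^{4n}),
\end{equation}
where $q$ runs over rational primes.

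Both heights are degrees of the cotangent line at $P$, with the same metrics. The integral structures agree at the primes not dividing $m$. So localize at a prime of $L$ above some $q\mid m$. Let $X'$ be the image of $X$ in $X_3$ or $X_4$, choosing a level prime to $q$. Let $\cX'$ be its minimal regular model and $P'$ the image of $P$. The dualizing sheaf of a semistable model is compatible with base change and minimal desingularization, so $P^*\cL=P'^*\omega_{\cX'}$. Let $q^a$ be the largest power of $q$ not exceeding $qm^{4n}$. It suffices to prove that
\begin{equation}\label{lattices}
q^aP^*\omega_\cX\subseteq P'^*\omega_{\cX'}.
\end{equation}

Let $\pi:\cY\to\cX'$ be the normalization of $\cX'$ in the function field of $X$. At a generic point of the special fibre of $\cY$, the completed local rings form an extension of discrete valuation rings of some degree $\nu\leq m^{4n}$. The element $1/(q\nu)$ has trace $1/q$, so it is not in the inverse different. The different therefore divides $q\nu$, and hence divides $q^a$. (This argument is Lenstra's; see \cite[\S4.1]{javanpeykar}.)

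The sheaf $\omega_\cX^{\otimes3}$ is globally generated, so it has a section $s$ which generates it along $P$. Choose a regular model dominating both $\cX$ and $\cY$. It is obtained from $\cX$ by blowing up closed points, so $s$ remains a regular tricanonical form on it. It is also isomorphic to $\cY$ over the codimension one points of $\cY$. By the bound on the different, and because $\pi$ is \'etale on the generic fibre, $q^{3a}s$ is a regular section of $\pi^*\omega_{\cX'}^{\otimes3}$ in codimension one. Since $\cY$ is normal, it is regular everywhere. Pulling back along the section of $\cY$ which extends $P$ gives \eqref{lattices}, and so \eqref{compare}.

\emph{Step 4: from the point to the Jacobian.} Let $\gamma$ be the genus of $X$. Give $\cE:=H^0(\cX,\omega_\cX)$ the norms $\|\alpha\|^2=\frac i2\int\alpha\wedge\overline\alpha$, so that $h(\Jac X)=\widehat{\deg}\,\cE/[L:\Q]$. Let $\cE_j$ be the submodule of forms vanishing to order at least $j$ at $P$. The quotient $\cE_j/\cE_{j+1}$ is torsion-free. It has rank one for exactly $\gamma$ values of $j$, all at most $2\gamma-2$, and is zero otherwise.

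The section $P$ lies in the smooth locus of $\cX$, so the leading coefficient defines an injection
$$\cE_j/\cE_{j+1}\longrightarrow (P^*\omega_\cX)^{\otimes(j+1)}.$$
At an archimedean place write $\alpha=\sum_k b_ku^k\,du$ in a disc coordinate centred at $P$. Then $\|du\|=1$ at $P$. Integrating over the embedded disc $|u|<1/2$ gives
$$\|\alpha\|^2\geq\frac{\pi|b_j|^2}{(j+1)4^{j+1}}.$$
So the injection has norm at most $4^{j+1}$ for the quotient metric. Summing degrees over $j$, we find
$$h(\Jac X)\leq2\gamma^2\bigl(\max(h_\omega(P),0)+\log4\bigr).$$
The geometric components of $X_m$ are Galois conjugate, so $h(J)=(\dim J/\gamma)\,h(\Jac X)$. The proposition now follows from Step 1, \eqref{smallpoint} and \eqref{compare}.
\end{proof}

\subsection{Heights of isogeny factors.}

\begin{thm}[Gaudron--R\'emond {\cite[Th\'eor\`eme 1.4]{gr}}, Bost {\cite[Corollaire 8.4]{gr2}}]\label{isogeny}
Let $B$ and $B'$ be isogenous abelian varieties of dimension $b$ over a number field of degree $n$. Over that field there is an isogeny $B\to B'$ of degree at most
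$$\Xi(B):=\left((14b)^{64b^2}\,n\,\max(h(B),\log n,1)^2\right)^{1024b^3},$$
and so $h(B')\leq h(B)+\frac12\log\Xi(B)$. Moreover $h(B)\geq-\frac b2\log(2\pi^2)$.
\end{thm}

If $A$ is an isogeny factor of $B$, apply this with $B'=A\times A'$, and use the lower bound for $h(A')$. The result is
\begin{equation}\label{factor}
h(A)\leq h(B)+\tfrac12\log\Xi(B)+2\dim B.
\end{equation}

\section{Proof of Theorem \ref{potmod}.}\label{potmodsection}

We first fix some moduli spaces. Let $E_0$ be a totally real field, with ring of integers $\oo$ and different $\mathfrak d$. The elliptic curve $X_0(11)/\Q$ contains $\mu_5$. Hence $B_0:=X_0(11)\otimes_\Z\mathfrak d^{-1}$ is an abelian variety with real multiplication by $\oo$ which contains $\mu_5\otimes\mathfrak d^{-1}$. Let $\mathcal M_{E_0}/\Q$ be the moduli space of abelian varieties with real multiplication by $\oo$, polarized by the polarization module of $B_0$, together with an embedding of $\mu_5\otimes\mathfrak d^{-1}$ (see \cite{rapoport}).

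This is a smooth geometrically irreducible fine moduli scheme of dimension $[E_0:\Q]$, and $B_0$ gives a rational point of it. For $N$ prime to $5$, the $N$-torsion of its universal abelian scheme $\cB$ has cyclotomic determinant over $\oo/N$. By strong approximation its geometric monodromy group is $\SL_2(\oo/N)$.

\begin{proof}[Proof of Theorem \ref{potmod}.]
Take $p$ from Lemma \ref{irreducible}. From now on all constants depend only on $(d,g,p)$. Fix $\iota$ and put $\rho:=\rho_{A,\iota}$, so that $\rhobar$ is irreducible.

\emph{The dihedral case.} Since $p\equiv1\pmod{4d}$, the cyclic extension $K(\zeta_p)/K$ has degree divisible by $4$. Its quadratic subextension is therefore totally real. Suppose that $\rhobar|_{G_{K(\zeta_p)}}$ is reducible. It is then a sum of two characters. They are distinct, since otherwise $\rhobar$ would have cyclic projective image and be reducible. By Theorem \ref{lifting}(2) we can take $K'=K$. So assume from now on that $\rhobar|_{G_{K(\zeta_p)}}$ is irreducible.

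\emph{A second prime.} Let $p'$ be the least prime greater than $p$ with $p'\equiv1\pmod{4d}$. Let $\rhobar'$ be the representation on the $p'$-torsion of $y^2=x^3-x$. By automorphic induction, this curve is modular over every totally real field.

We claim that $\rhobar'|_{G_{K(\zeta_{p'})}}$ is absolutely irreducible. The representation $\rhobar'$ is induced from $\Q(i)$. The image of $G_{\Q(i)}$ is the full split torus, as one sees from inertia at the two primes above $p'$. So on $G_{\Q(i,\zeta_{p'})}$ the ratio of the two characters has order $(p'-1)/2>d$, and it remains nontrivial on $G_{K(i,\zeta_{p'})}$. Also $i\notin K(\zeta_{p'})$, because the quadratic subextension of $K(\zeta_{p'})/K$ is totally real. This proves the claim.

\emph{The curve.} Choose a totally real field $E_0$ of degree $2\cdot g!$ in which $p$ and $p'$ are inert. Put $k:=\oo/p$, $k':=\oo/p'$, and
$$G:=\PSL_2(k)\times\PSL_2(k').$$
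Every element of $\F_p$ is a square in $k$, and likewise for $p'$. So the projective monodromy of $\cB[pp']$ takes values in $G$ on the whole arithmetic fundamental group. It defines a geometrically irreducible $G$-torsor over $\mathcal M_{E_0}$, defined over $\Q$.

By Bertini's theorem, a general linear section of $\mathcal M_{E_0}$ of dimension one is smooth and has geometrically irreducible preimage in this torsor. Take such a section over $\Q$, close to a real linear section passing transversally through a real point. Removing a closed point if necessary, we get a smooth affine curve $U\subset\mathcal M_{E_0}$ with $U(\R)\neq\varnothing$, and a geometrically irreducible $G$-torsor $Z\to U$ over $\Q$. These data depend only on $(d,g,p)$ and can be found by a terminating search.

Complex conjugation at a real point of $U$ gives an element $\tau\in G$, together with a point $z\in Z(\CC)$ satisfying $\tau\overline z=z$. Both components of $\tau$ have order two, because complex conjugation has determinant $-1$.

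\emph{The twist.} The representation $\rhobar$ can be realized over $\F_{p^{g!}}$, all of whose elements are squares in $k$. So the projectivizations of $\rhobar$ and $\rhobar'$ define a homomorphism $\varphi:G_K\to G$. Both representations are odd, and all involutions in $\PSL_2$ of a finite field are conjugate. Hence $\varphi$ takes every complex conjugation to a conjugate of $\tau$.

Let $M/K$ be the extension cut out by $\rhobar$, $\rhobar'$ and $\mu_{pp'}$. It has bounded degree and is unramified over $\Q$ outside $2pp'D_KN_S$. So $D_M\leq(2D_KN_S)^c$. Proposition \ref{twists} gives a totally real Galois extension $K'/K$ satisfying the required bounds, with $K'\cap M=K$. It also gives a point of $Z$ lying over some $u\in U(K')$. For $B:=\cB_u$, the projective representations on $B[p]$ and $B[p']$ are conjugate to those of $\rhobar|_{G_{K'}}$ and $\rhobar'|_{G_{K'}}$. In other words, $B[p]$ and $B[p']$ are twists of these representations by characters.

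Since $K'\cap M=K$, the representations $\rhobar|_{G_{K'(\zeta_p)}}$ and $\rhobar'|_{G_{K'(\zeta_{p'})}}$ are still absolutely irreducible. Twisting by a character of finite order preserves modularity. So Theorem \ref{lifting}(1) at $p'$ shows that $B$ is modular. Then $\rhobar|_{G_{K'}}$ is the reduction of a modular representation, and Theorem \ref{lifting}(1) at $p$ shows that $A/K'$ is modular.
\end{proof}

\section{Proof of Theorem \ref{main}.}

We first treat abelian varieties which are already modular.

\begin{lem}\label{modularcase}
Let $F$ be totally real of degree $n$. Let $A/F$ be a modular abelian variety of $\GL_2$-type and dimension $g$, with good reduction outside the primes dividing a positive integer $N$. If $n$ is even, assume that $A$ has a discrete prime $v$. Then $h(A)\leq(2D_FN)^c$, with $c=c(n,g)$ effectively computable.
\end{lem}

\begin{proof}
If $F=\Q$, replace it by the cyclic cubic field of conductor $7$, using Lemma \ref{basic} and Theorem \ref{lifting}(3). So we may assume $n\geq2$. Let $\Pi$ be an automorphic representation attached to $A$. By local-global compatibility \cite{carayol,taylor89}, the conductor of $\Pi$ divides that of $A$. By \cite{bk}, the conductor of $A$ divides $N^c$ for an integer $c=c(n,g)$.

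Suppose that $n$ is even. We claim that $\Pi_v$ is essentially square-integrable. Otherwise $\Pi_v$ and its finitely many Galois conjugates are principal series. By local class field theory, all the characters defining them become unramified over a single finite abelian extension of $F_v$. By local-global compatibility, $V_p(A)$ becomes unramified over that extension for $p$ prime to $v$. So $A$ acquires good reduction there, a contradiction.

Take $\Sigma:=\varnothing$ if $n$ is odd and $\Sigma:=\{v\}$ if $n$ is even. Then $\Pi$ and its contragredient have Jacquet--Langlands transfers to $\BB^\times$, with nonzero fixed vectors at level $m:=12N^c$. By \cite{carayol}, some $\rho_{A,\iota}$ occurs in $V_p(J)\otimes\Qbar_p$, where $J$ is the Jacobian of $X_m$. Faltings' isogeny theorem gives $\Hom_F(J,A)\neq0$. By Lemma \ref{basic}, $A$ is then an $F$-isogeny factor of $J^g$.

Apply \eqref{factor} with $B=J^g$. Its right-hand side is bounded by a polynomial in $n$, $\dim B$ and $\max(h(B),1)$. Proposition \ref{shimura} completes the proof.
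\end{proof}

\begin{proof}[Proof of Theorem \ref{main}.]
Take $K'/K$ from Theorem \ref{potmod}. If $d$ is odd, let $\Gamma\subseteq\Gal(K'/K)$ be a $2$-Sylow subgroup. If $d$ is even, let $\Gamma$ be the decomposition group of a prime of $K'$ above a discrete prime $v$ of $A$. In both cases $\Gamma$ is solvable. By Lemma \ref{basic} and Theorem \ref{lifting}(3), $A$ is modular over the fixed field $F$ of $\Gamma$.

In the first case $F$ has odd degree. In the second case $F$ has a prime above $v$ with completion $K_v$, and this prime is discrete for $A/F$. In both cases $[F:\Q]\leq c$ and $D_F\leq D_{K'}\leq(2D_KN_S)^c$. The stable height is unchanged by base change, so Lemma \ref{modularcase} with $N=N_S$ gives \eqref{mainbound}.
\end{proof}

\section{Proofs of Corollaries \ref{count}, \ref{semistable} and \ref{points}.}

\begin{proof}[Proof of Corollary \ref{count}.]
Put $R:=2D_KN_S$. There are at most $R^c$ fields $K'$ satisfying the bounds of Theorem \ref{potmod}. Over each of them there are at most $R^c$ newforms of parallel weight two and conductor dividing $N_S^c$. For $K'=\Q$ this is classical. Otherwise it follows from the Jacquet--Langlands correspondence, together with Proposition \ref{shimura} in odd degree and Eichler's mass formula \cite[Chapter 26]{voight} in even degree.

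Fix a prime $p$. A newform attached to $A/K'$ determines the irreducible representation $\rho_{A,\iota}|_{G_{K'}}$ for some $\iota$. It therefore determines $\rho_{A,\iota}$ up to a character of $\Gal(K'/K)$. By Lemma \ref{basic} and Faltings' isogeny theorem, $\rho_{A,\iota}$ and $g$ determine the isogeny class of $A$. This proves the first assertion.

Let $d$ be odd. By Theorems \ref{main} and \ref{isogeny}, every abelian variety isogenous to $A$ is the quotient of $A$ by a subgroup of order at most $R^c$. The group $(\Q/\Z)^{2g}$ has at most $R^c$ such subgroups, after increasing $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{semistable}.]
Suppose that $A$ is semistable outside $S_0$ and that Theorem \ref{main} does not apply. Then $A$ has no discrete prime, so it has good reduction outside $S_0$. By \cite{faltings} there are only finitely many such $A$ of dimension $g$.
\end{proof}

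\begin{proof}[Proof of Corollary \ref{points}.]
Let $\cB\to Y$ be the given abelian scheme. Spread it out over a projective model of $Y$ over $\oo_{K_0}[1/N_0]$, and fix a prime $\ell\nmid N_0$. By properness, the fibre $\cB_P$ at any algebraic point has good reduction outside $N_0$.

By Zarhin's trick, $(\cB\times\cB^\vee)^4$ is principally polarized. Its theta constants define a finite morphism from a finite \'etale cover of $Y$ to a projective space. So $h(P)$ is bounded by an effective linear function of the theta height of the fibre. The explicit comparison of theta and Faltings heights \cite[Corollary 1.3]{pazuki} then gives
\begin{equation}\label{heights}
h(P)\leq c\max(h(\cB_P),1)\qquad(P\in Y(\Qbar)),
\end{equation}
with $c=c(Y)$. Now apply Theorem \ref{main}, with $S$ the set of primes of $K$ dividing $N_0$, so that $N_S\leq N_0^d$.
\end{proof}

\section{Proof of Theorem \ref{example}.}

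We construct a variety with several finite maps to $Y$, such that each point is sent by at least one of them to an abelian variety with a discrete prime.

\begin{proof}[Proof of Theorem \ref{example}.]
Put $n:=\dim Y$. Let $y\in Y(\Q)$ be the given point, and $q$ a prime at which its fibre does not have potentially good reduction. Let $\Omega\subseteq Y(\Qbar_q)$ be the set of points whose fibre does not have potentially good reduction. It contains $y$. It is open, because its complement is the preimage of the integral points of the coarse moduli scheme of polarized abelian varieties.

After a Veronese embedding, there are rational linear forms $x_1,\ldots,x_{n-1}$ cutting out a smooth geometrically irreducible curve on $Y$ through $y$. By Lemma \ref{split} there is a form $f$ over $\Q_q$, of some large degree $b$, whose zeros on this curve are distinct and lie in $\Omega$. By approximation we may take $f$ over $\Q$. Choose a rational form $f_0$ of degree $b$ vanishing at none of these zeros. Then
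$$u:=(f_0:x_1^b:\cdots:x_{n-1}^b:f):Y\longrightarrow\PP^n$$
is finite and flat, and its fibre over $(1:0:\cdots:0)$ lies in $\Omega$. By continuity of roots, there is a ball $D\subset\PP^n(\Qbar_q)$ about this point with $u^{-1}(D)\subseteq\Omega$.

The polydiscs $D_i:=\{t:|t_i|=\max_j|t_j|\}$, for $0\leq i\leq n$, cover $\PP^n(\Qbar_q)$. For each $i$, the set of $\theta\in\PGL_{n+1}(\Q_q)$ with $\theta(D_i)\subseteq D$ has nonempty interior. By weak approximation we can choose $\theta_0,\ldots,\theta_n\in\PGL_{n+1}(\Q)$ such that $\theta_i(D_i)\subseteq D$ and each $\theta_i$ is as close as we like to the identity over $\R$. We can also ensure that the branch divisors of the covers $\theta_i^{-1}\circ u$ have pairwise no common component, since this holds on a nonempty Zariski open set of tuples.

Let $V$ be the fibre product of these $n+1$ covers of $\PP^n$. It is finite and flat over $\PP^n$, and each projection $V\to Y$ is finite and surjective. By purity of the branch locus and the simple connectedness of $\PP^n$, the geometric Galois closures of the covers are linearly disjoint. So $V$ is geometrically irreducible. Since $Y$ is smooth with a real point, $u$ is \'etale at some real point. As the $\theta_i$ are close to the identity, $V$ then has a smooth real point. By \cite{mb}, its totally real points are Zariski dense.

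Now let $K$ be any totally real number field, and let $(y_0,\ldots,y_n)\in V(K)$ lie over $t\in\PP^n(K)$. Fix an embedding $K\to\Qbar_q$, and choose $i$ with $t\in D_i$. Then $u(y_i)=\theta_i(t)\in D$, so $y_i\in\Omega$. Hence the fibre over $y_i$ has a discrete prime. It also has good reduction outside the integer $N_0$ of the preceding proof. Theorem \ref{main} and \eqref{heights} therefore bound $h(y_i)$ effectively in terms of $Y$ and $K$. We compute $V(K)$ by listing the points of $Y(K)$ below this bound and examining their finite fibres under the $n+1$ projections.

Finally we construct $Y$ of any dimension $n\geq1$. Take $E_0$ of degree $n+1$ in Section \ref{potmodsection}. The minimal compactification of $\mathcal M_{E_0}$ is projective over $\Q$ and adds finitely many points. Let $Y$ be a general hypersurface section of large degree through the rational point given by $B_0$. It is smooth and geometrically irreducible, and it misses the cusps, so it is of Hilbert type. Its fibre $B_0$ has multiplicative reduction at $11$.
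\end{proof}

\renewcommand{\refname}{References.}
\end{document}
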